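\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
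\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Liftings and deformations of minimal models in every characteristic via formal discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety over a perfect field, or more generally a $\QQ$-factorial Cohen--Macaulay terminal one. We prove that each projective deformation of $X$ over a reduced complete local ring induces a formal deformation of every Cohen--Macaulay minimal model of $X$. In particular, liftability to characteristic zero is a birational invariant of Calabi--Yau varieties, in all dimensions and for all primes. Hacon and Witaszek had obtained this for threefolds in characteristic $p>5$, assuming resolution of singularities in dimension four. We deduce that birational Calabi--Yau varieties have the same reduced versal deformation ring over the Witt vectors. If they are smooth, of dimension at most $p-2$, and one of them lifts to the Witt vectors, then they also have the same Hodge numbers.
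\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Deformations of birational varieties}

Let $k$ be a perfect field and $X$ a normal projective variety over $k$; varieties are geometrically integral. Let $\Lambda$ be a complete Noetherian local ring with residue field $k$. A \emph{projective deformation} of $X$ over $\Lambda$ is a flat projective $\Lambda$-scheme with closed fibre $X$. A \emph{formal deformation} is a compatible system of flat deformations over the rings $\Lambda/\fm^j$. If $k$ has characteristic $p>0$ and $\Lambda$ is a discrete valuation ring of characteristic zero, one speaks of a \emph{lift}.

Given a birational map $\phi\colon X\dashrightarrow Y$ to a normal projective variety, let $U\subset Y$ be the largest smooth open subset on which $\phi^{-1}$ is an open immersion. We view $U$ inside $X$ as well. The map $\phi$ is a \emph{birational contraction} if $Y\setminus U$ has codimension at least two. In this case we say that a deformation of $X$ \emph{induces} a formal deformation of $Y$ if the two agree along $U$. The induced deformation is unique when it exists. Here is what is known about its existence.

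\begin{itemize}
\item \textit{Complex threefolds} (Koll\'ar--Mori \cite{KM92}): flips and flops extend to families. Wang \cite[\S4]{Wang} conjectured that K-equivalent complex manifolds of any dimension have the same local moduli.
\item \textit{Higher dimension in characteristic zero} (de Fernex--Hacon \cite{dFH}): steps of the minimal model program can be compared across a family by means of extension theorems for pluricanonical forms. These rest on vanishing theorems that fail in characteristic $p$.
\item \textit{Morphisms} (see Cynk--van Straten \cite{CvS} and Liedtke--Satriano \cite{LS}): if $\phi$ is a morphism with $R^1\phi_*\cO_X=0$, every deformation of $X$ induces one of $Y$. In the other direction, some smooth blow-ups of projective space do not lift \cite{LS}. So liftability is not a birational invariant in general.
\item \textit{Threefolds in mixed characteristic} (Hacon--Witaszek \cite[Theorems 1.3 and 1.4]{HW23}): let $\cX$ be a projective lift of a $\QQ$-factorial terminal threefold $X$ with $K_X$ pseudo-effective. Assume that $p>5$ and that log resolutions exist for the fourfolds birational to $\cX$. Then some minimal model of $X$ lifts, and all $\QQ$-factorial ones do if $N^1(\cX)\to N^1(X)$ is surjective. Under the same assumptions, liftability is a birational invariant of Calabi--Yau threefolds.
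\end{itemize}

The last result addresses the question of whether liftability passes to minimal models \cite[Question 5.2]{HW19}. Its proof runs a minimal model program on $\cX$, which accounts for the restrictions. We answer this question for lifts to characteristic zero, with no restriction on the dimension or on $p$ and no resolution hypothesis.

\subsection{Main result: deformations pass to minimal models}

A \emph{minimal model} is a projective terminal variety with nef canonical class. We write $R_2$ and $S_3$ for Serre's conditions. Terminal varieties are $R_2$ \cite[Corollary 2.30]{Kol}, and Cohen--Macaulay varieties are $S_3$.

\begin{theorem}\label{thm:minimal}
Let $X$ be a $\QQ$-factorial terminal projective variety over $k$, and let $Y$ be a minimal model birational to $X$. Assume that $X$ and $Y$ are $S_3$ and that $\Lambda$ is reduced. Then every projective deformation of $X$ over $\Lambda$ induces a formal deformation of $Y$. If $H^2(Y,\cO_Y)=0$, the latter comes from a projective deformation.
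\end{theorem}

This is a case of the following statement. We write $\phi^*=f_*g^*$, where $f$ and $g$ are the projections from the normalized graph of $\phi$ to $X$ and $Y$. Canonical divisors are chosen so that $\phi_*K_X=K_Y$.

\begin{theorem}\label{thm:main}
Let $\phi\colon X\dashrightarrow Y$ be a birational contraction of projective varieties, commuting with morphisms to a projective variety $T$. Suppose that $X$ is $\QQ$-factorial, terminal and $S_3$, that $Y$ is $R_2$ and $S_3$, and that one of the following holds:
\begin{itemize}
\item[\textup{(a)}] $K_Y$ is $\QQ$-Cartier and nef over $T$, and $E:=K_X-\phi^*K_Y$ is effective;
\item[\textup{(b)}] $-K_X$ is nef over $T$.
\end{itemize}
If $\Lambda$ is reduced, every projective deformation $\cX$ of $X$ over $\Lambda$ induces a formal deformation $\cY$ of $Y$. Moreover, a line bundle on $\cX$ whose restriction to $U$ extends to a line bundle on $Y$ induces a line bundle on $\cY$.
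\end{theorem}

Case (b) covers the divisorial contractions and flips of a $K_X$-minimal model program, as well as flops, whenever the source and the target are $S_3$. For smooth varieties we add a first-order statement, which has a much shorter proof. It applies to $k[\varepsilon]$ and to $W_2(k)$.

\begin{theorem}\label{thm:first}
Let $X$ and $Y$ be birational smooth projective varieties such that $f^*K_X-g^*K_Y$ is effective. This holds if $K_Y$ is nef, or if $X$ and $Y$ are K-equivalent. If $\fm_\Lambda^2=0$, then every deformation of $X$ over $\Lambda$ induces one of $Y$.
\end{theorem}

\subsection{Application I: birational invariance of liftability}

Assume that $k$ has characteristic $p>0$. Let $R_X$ be the hull of the deformation functor of $X$ over the Witt vectors $W(k)$. By a \emph{Calabi--Yau variety} we mean a $\QQ$-factorial Cohen--Macaulay terminal projective variety of dimension $n\geq3$ with $\omega_X\cong\cO_X$ and $H^i(X,\cO_X)=0$ for $0<i<n$.

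\begin{cor}\label{cor:lift}
Let $X$ and $Y$ be birational $\QQ$-factorial $S_3$ minimal models with $H^2(X,\cO_X)=H^2(Y,\cO_Y)=0$, for instance birational Calabi--Yau varieties.
\begin{itemize}
\item[\textup{(i)}] Over a complete discrete valuation ring with residue field $k$, projective deformations of $X$ and of $Y$ correspond bijectively, and corresponding deformations are birational. In particular, $X$ lifts over such a ring if and only if $Y$ does.
\item[\textup{(ii)}] The $W(k)$-algebras $(R_X)_{\mathrm{red}}$ and $(R_Y)_{\mathrm{red}}$ are isomorphic.
\item[\textup{(iii)}] If $X$ and $Y$ are smooth, then $R_X$ is a power series ring over $W(k)$ if and only if $R_Y$ is.
\end{itemize}
\end{cor}

\begin{rmk}[Threefolds]
Terminal threefolds are Cohen--Macaulay when $p>5$ \cite{ABL}. So part (i) contains \cite[Theorem 1.4]{HW23} and makes it unconditional.
\end{rmk}

\subsection{Application II: Hodge numbers}

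Kontsevich proved that birational smooth minimal models in characteristic zero have the same Hodge numbers. His proof uses resolution of singularities. Since Corollary \ref{cor:lift} lifts the birational map, we can bring the conclusion back to characteristic $p$.

\begin{cor}\label{cor:hodge}
In Corollary \ref{cor:lift}, assume that $k$ is algebraically closed, that $X$ and $Y$ are smooth of dimension at most $p-2$, and that $X$ lifts to $W(k)$. Then $h^b(X,\Omega^a_X)=h^b(Y,\Omega^a_Y)$ for all $a,b$.
\end{cor}

\subsection{Method of proof}

The obstruction to deforming $Y$ sits at the codimension-two points of $Y\setminus U$. Near such a point we sweep out $Y$ by formal discs and deform them inside $\cX$. The deformed discs give a chart of $\cY$, unless one of them acquires negative degree with respect to an ample linear system on $Y$.

The main step, Proposition \ref{prop:bend}, is a bend-and-break argument. A disc in $\cX$ degenerates in the closed fibre to an arc and a $1$-cycle, its bubble. For a suitable negative disc of least degree, we bound the $K_X$-degree of the bubble from below by a discrepancy of $X$. The hypotheses of Theorem \ref{thm:main} contradict this bound.

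Deforming a curve until it breaks is Mori's idea \cite{Mori}. The use of Weierstrass preparation to control deformations of arcs comes from Drinfeld \cite{Dri}. Lemma \ref{lem:jets} is a characteristic-free form of the comparison between jets and discrepancies of Ein--Musta\c{t}\u{a}--Yasuda \cite{EMY} and Ein--Lazarsfeld--Musta\c{t}\u{a} \cite{ELM}. The depth arguments of Section \ref{sec:depth} follow Grothendieck \cite{SGA2}.

\section{Deformations and depth}\label{sec:depth}

\subsection{The relative canonical divisor}

\begin{lemma}\label{lem:cartier}
Let $\cX$ be a projective deformation of $X$ over a discrete valuation ring. If $X$ is $R_2$ and $S_3$ and $iK_X$ is Cartier, then $iK_\cX$ is Cartier and restricts to $iK_X$.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer and $\cF=\cO_\cX(iK_\cX)$, a reflexive sheaf on the normal scheme $\cX$. Then $\cF/\pi\cF$ is a subsheaf of $\cO_X(iK_X)$, and the quotient $Q$ is supported on the singular locus. Suppose that $x$ is a generic point of its support. As $\cO_{X,x}$ has depth at least $3$, we get $H^1_x(\cF/\pi\cF)=Q_x$ and $H^2_x(\cF/\pi\cF)=0$. This gives an exact sequence
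\[
0\to Q_x\to H^2_x(\cF)\xrightarrow{\ \pi\ }H^2_x(\cF)\to0 .
\]
Since $\cF$ is $S_2$ and $\dim\cO_{\cX,x}\geq4$, the module $H^2_x(\cF)$ is finitely generated, by Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}. It vanishes by Nakayama's lemma. So $Q=0$, and $\cF$ is invertible.
\end{proof}

\subsection{Extending a deformation from an open subset}

Let $Y$ be an $S_3$ variety and $U\subset Y$ an open subset whose complement has codimension at least two. Let $\cU$ be a formal deformation of $U$ over $\Lambda$. Let $\cL$ be a line bundle on $\cU$ whose reduction extends to a line bundle $L$ on $Y$. An Artin local $\Lambda$-algebra $S$, with residue field $\kappa\supset k$, is \emph{good for $\cL$} if
\[
\Gamma(U\cap Y_1,\cL_S)\longrightarrow\Gamma(U\cap Y_1,L)\otimes_k\kappa=\Gamma(Y_1,L)\otimes_k\kappa
\]
is surjective for every affine open $Y_1\subset Y$.

\begin{lemma}\label{lem:good}
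There is an ideal $J_\cL\subset\Lambda$ such that $S$ is good for $\cL$ if and only if $J_\cL S=0$. If $J_\cO=0$, then $\cU$ extends to a unique formal deformation $\cY$ of $Y$. If also $J_\cL=0$, then $\cL$ extends to a line bundle on $\cY$.
\end{lemma}

\begin{proof}
Fix $Y_1$ and $S=\Lambda/\fm^j$. Let $\partial\colon C^0\to C^1$ be the first map of a \v{C}ech complex of $\cL_S$ on $U\cap Y_1$. Its terms are flat, hence free, over $S$. Write $C^0=M\oplus N$, with $M$ lifting the kernel of $\partial\otimes k$. Then $\partial|_N$ is split injective, so $\ker\partial$ is identified with the kernel of a map of free modules $\delta\colon M\to C^1/\partial N$. This description commutes with base change. By Nakayama's lemma, an $S$-algebra satisfies the surjectivity condition for $Y_1$ exactly when the entries of $\delta$ vanish in it. These entries, for all $Y_1$, generate ideals of the rings $\Lambda/\fm^j$, and $J_\cL$ is their limit.

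If $\delta=0$, then $\ker\partial$ is flat and commutes with base change. So if $J_\cO=0$, the direct images of the sheaves $\cO_{\cU_S}$ define a formal deformation of $Y$. It is unique because $Y$ is $S_2$. If also $J_\cL=0$, local generators of $L$ lift to generators of the direct image of $\cL_S$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $S$ have residue field $k$. Let $Y'\to Y$ be a flat morphism from an affine scheme, whose image contains the codimension-two points of $Y$ outside $U$. Let $U'$ be the preimage of $U$. Suppose that $Y'$ has a flat deformation $Y'_S$ such that $U'\to U$ lifts to $U'_S\to\cU_S$, and that $\cL_S$ becomes trivial on $U'_S$. Then $S$ is good for $\cL$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is affine. By induction on the length, it suffices to lift a section $h$ of $\cL_{S'}$ along a surjection $S\to S'$ with kernel of length one. Let $o\in H^1(U,L)$ be the obstruction.

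By flat base change, $\Gamma(U',\cO)=\Gamma(Y',\cO)$, and the same equality follows over $S'$. So the pull-back of $h$ extends to the affine scheme $Y'_{S'}$, and therefore lifts to $S$. Thus $o$ maps to zero in $H^1(U,L)\otimes_{\cO(Y)}\cO(Y')$. By flatness, the support $Z$ of $o$ has codimension at least three. The elements of $H^1(U,L)=H^2_{Y\setminus U}(L)$ supported on $Z$ form the group $H^2_Z(L)$, which vanishes because $Y$ is $S_3$.
\end{proof}

\section{Discs and their bubbles}\label{sec:discs}

\subsection{Basic definitions and notation}

In Sections \ref{sec:discs} and \ref{sec:bend}, the field $k$ is algebraically closed, and $R$ is a complete discrete valuation ring with residue field $k$ and uniformizer $\pi$. We fix the following data.
\begin{itemize}
\item A projective deformation $\cX\subset\PP^N_R$ of an $n$-dimensional terminal variety $X$, with $K_\cX$ $\QQ$-Cartier. We write $A$ for the hyperplane class and $\cC\subset\Aff^{N+1}_R$ for the affine cone. The part of $\cC\setminus0$ over the smooth locus of $\cX\to\Spec R$ is denoted by $\cC^\circ$.
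\item A non-empty linear system $\fd\subset|L|$ of Cartier divisors on $X$, with base ideal $\fb$ and associated rational map $\Phi$. We let $Z$ be the union of its base locus and the singular locus of $X$. The line bundle $L$ need not extend to $\cX$.
\end{itemize}

A \emph{test ring} is a complete discrete valuation ring $V$ dominating $R$, with algebraically closed residue field $\kappa$. Our assumptions are preserved by base change to $V$. Indeed, an exceptional divisor over $X_\kappa$ can be spread out and specialized to one over $X$ with the same discrepancy.

\begin{definition}
A \emph{disc} over a test ring $V$ is a point $s=(s_0,\dots,s_N)\in\cC(V[[\zeta]])$ such that:
\begin{itemize}
\item[(D1)] $s$ maps $\Spec V[[\zeta]][1/\pi]$ into $\cC^\circ$;
\item[(D2)] the reduction of $s$ is $\zeta^dt$ with $t(0)\neq0$, and the arc $\gamma=[t]\colon\Spec\kappa[[\zeta]]\to X$ is not contained in $Z$.
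\end{itemize}
We call $d$ the \emph{degree} of $s$ and $\gamma(0)$ its \emph{centre}.
\end{definition}

The blow-up of the ideal $(s_0,\dots,s_N)$ of $V[[\zeta]]$ maps to $\cX_V$. As a cycle, its special fibre is the strict transform of $\Spec\kappa[[\zeta]]$ plus a sum of proper curves. The image of this sum is an effective $1$-cycle $\beta(s)$ on $X_\kappa$, the \emph{bubble} of $s$. It is zero if $d=0$. By the projection formula, it can be computed on any integral model dominating the blow-up. It is unchanged by extensions of $V$ and by substitutions $\zeta\mapsto\zeta+a$ with $a\in\fm_V$.

For an effective $\QQ$-Cartier divisor $D$ on $X$ not containing $\gamma$, put
\[
\nu_D(s)=D\cdot\beta(s)+\ord_\gamma D,\qquad
\mu(s)=L\cdot\beta(s)+\ord_\gamma\fb=\min_{D\in\fd}\nu_D(s).
\]
The disc is \emph{negative} if $\mu(s)<0$. A negative disc has positive degree.

\subsection{Families of discs}

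Let $B$ be a complete Noetherian local domain dominating $R$, with residue field $k$. A \emph{family} over $B$ is a point $\bs\in\cC(B[[\zeta]])$ whose reduction modulo $\fm_B$ satisfies (D2). By Weierstrass preparation, $\bs^{-1}(\cC\setminus\cC^\circ)$ is finite over $B$. Let $B^\circ\subset\Spec B$ be the open complement of its image.

A \emph{test point} is an $R$-homomorphism $\theta$ from $B$ to a test ring $V$, with kernel in $B^\circ$. It need not be local. For example, let $B$ be normal and $B^\circ\ne\emptyset$, and let $\fq$ be a prime of height one containing $\pi$. Embedding $B_\fq$ in a test ring that dominates it gives a test point $\theta_\fq$.

For a test point $\theta$ and $a\in\fm_B$, put
\[
\bs^{\theta,a}=\theta\big(\bs(\zeta+a)\big)\in\cC(V[[\zeta]]).
\]
This is a disc. Condition (D1) holds by the choice of $\theta$. For (D2), take a form $F$ over $R$ whose reduction vanishes on $Z$ but not on $\bs\bmod\fm_B$. Then $F(\bs)$ is a unit times a monic polynomial, so $F(\bs^{\theta,a})$ has non-zero reduction.

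A series in $B[[\zeta]]$ is \emph{split} if it is a unit times a product of factors $\zeta-a$ with $a\in\fm_B$. Finitely many series with non-zero reduction become split once $B$ is replaced by its normalization in a suitable finite extension.

\begin{lemma}[Conservation]\label{lem:cons}
\textup{(i)} Let $D$ be an effective Cartier divisor on $X$. Let $F$ be a form of positive degree over $R$ whose reduction vanishes on $D$, and suppose that $F(\bs)$ is split. Then
\[
\nu_D(\theta):=\sum_a\nu_D(\bs^{\theta,a})
\]
does not depend on the test point $\theta$. Here $a$ runs through roots of $F(\bs)$, one for each value of $\theta(a)\bmod\fm_V$.

\textup{(ii)} Let $s$ be a disc over $R$, and $\mathcal D$ an effective Cartier divisor on $\cX$ not containing its arc. Then $\nu_{\mathcal D|_X}(s)$ is the degree over $R[1/\pi]$ of the divisor $s^*\mathcal D$ on $\Spec R[[\zeta]][1/\pi]$. In particular, $A\cdot\beta(s)$ is the degree of $s$.
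\end{lemma}

\begin{proof}
(i) Let $w$ be the Weierstrass polynomial of $F(\bs)$. The zero scheme of $\bs$ lies in $\{w=0\}$, so it is a closed subscheme of $\PP^1_B$. Let $P$ be its blow-up, and $\widehat P$ the pull-back of $P$ to $\Spec B[[\zeta]]$. Then $\bs$ defines a morphism $\widehat P\to\cX$. A subscript $0$ will denote reduction modulo $\pi$. The pull-back of $\cO_X(D)$ to $\widehat P_0$ is trivialized by its canonical section where $w\neq0$. The map $B[\zeta]\to B[[\zeta]]$ is flat and is an isomorphism modulo $w$. So by formal gluing \cite[Tag 05ES]{Stacks}, this bundle and the trivial bundle on $\{w\ne0\}$ glue to a line bundle $\mathcal M$ on $P_0$.

Over $B^\circ$ we have $P=\PP^1$. Taking the closure of $B^\circ$ in the Hilbert scheme of $P/B$ gives an integral projective $B$-scheme $\Sigma$, together with a flat family of curves in $P\times_B\Sigma$. Since $B$ is complete and $\Sigma$ is connected, $\Sigma_0$ is connected. Hence $\mathcal M$ has the same degree on all curves parametrized by $\Sigma_0$.

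A test point lifts to $\Spec V\to\Sigma$. By flatness, the corresponding curve over $V$ is the blow-up of $\PP^1_V$ along the pulled-back zero scheme. The degree of $\mathcal M$ on the strict transform of $\PP^1_\kappa$ is the sum of the orders of $D$ along the arcs of the discs $\bs^{\theta,a}$. The other components of the special fibre contribute $\sum_aD\cdot\beta(\bs^{\theta,a})$. So the common degree is $\nu_D(\theta)$.

(ii) Take $B=R$ and $F$ vanishing on $\mathcal D$. The gluing now gives a line bundle on all of $P$, and we compare its degrees on the two fibres. For the last assertion, let $\mathcal D$ be a hyperplane missing the centre.
\end{proof}

\subsection{Rescaling}

\begin{lemma}\label{lem:zoom}
Let $s$ be a disc of degree $d>0$ with centre $x\notin Z$. There are a morphism $h\colon\PP^1_\kappa\to X_\kappa$ with $h(\infty)=x$ and finitely many discs $s^a$ of degree less than $d$, whose arcs are germs of $h$, such that
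\[
\mu(s)=\deg(\Phi\circ h)+\sum_a\mu(s^a).
\]
If $h$ is constant, some $s^a$ has positive degree.
\end{lemma}

\begin{proof}
Choose coordinates on $\PP^N_V$ none of which vanishes at $x$. Each $s_i$ then has Weierstrass degree $d$, and after extending $V$ it is split. By (D1), the roots of $s_0\cdots s_N$ are not all equal. Translate $\zeta$ so that $0$ is a root, and let $\rho\neq0$ be a root of least valuation. The series $\rho^{-d}s_i(\rho\xi)$ have coefficients in $V$, and they reduce to polynomials $h_i(\xi)$ of degree $d$. These define $h$, and $h(\infty)=x$.

For $a\in V$, put $s^a(\xi)=\rho^{-d}s(\rho\xi+\rho a)$. This is a disc. Its degree is the order of the vector $(h_i)$ at the residue $\bar a$. This order is less than $d$, because both $0$ and $1$ are roots of $h_0\cdots h_N$. Let $a$ run through lifts of the finitely many points of $\Aff^1_\kappa$ that are common zeros of the $h_i$ or that $h$ maps into $Z$. If $h$ is constant, the $h_i$ are proportional, so they have a common zero.

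Now blow up the ideal $(\zeta,\rho)$. The exceptional curve is a reduced $\PP^1_\kappa$ in the special fibre, with coordinate $\xi=\zeta/\rho$. On this model the map to $\cX$ is defined away from the common zeros of the $h_i$, and near $\xi=\bar a$ it is given by $s^a$. Therefore $\beta(s)=h_*[\PP^1]+\sum_a\beta(s^a)$. It remains to note that $\mu(s)=L\cdot\beta(s)$ and $\deg(\Phi\circ h)=\deg h^*L-\sum_a\ord_{\bar a}h^*\fb$.
\end{proof}

\section{Bend-and-break for discs}\label{sec:bend}

\subsection{Jets and discrepancies}

Let $X_0\subset\Aff^N$ be the chart $x_0\neq0$ of $X$, with ideal $I$ and coordinates $z_i=x_i/x_0$. Put $z=(z_1,\dots,z_n)$. Suppose given polynomials $f_{n+1},\dots,f_N\in I$ and $f_0$ with $f_0I\subset(f_{n+1},\dots,f_N)$, such that
\[
\Delta=f_0\cdot\det(\partial f_i/\partial z_j)_{i,j>n}
\]
is not zero on $X_0$. One can arrange that $\Delta\neq0$ at any prescribed point where $z\colon X_0\to\Aff^n$ is \'etale. Let $\cR$ be the divisor of $dz_1\wedge\dots\wedge dz_n$ on $X_0$. It is effective and $\QQ$-Cartier. We write $a(G)$ for the discrepancy of a divisor $G$ over $X$.

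\begin{lemma}\label{lem:jets}
Given $e$ and $r$, the following holds for all large $m$. Let $\gamma$ be an arc on $X_0$ over a field $\kappa\supset k$, not centred at the generic point, with $\ord_\gamma\Delta\leq e$ and $\ord_\gamma\cR=r$. Then there is a divisor $G$ over $X$, whose centre is the closure of $\gamma(0)$, such that the coefficients of $z(\gamma)\bmod\zeta^m$ generate over $k$ a field of transcendence degree at most
\[
nm-1-r-\min\{1,a(G)\}.
\]
\end{lemma}

\begin{proof}
Replace the coefficients of $z(\gamma)$ in degrees $j\geq m$ by independent variables $b_{ij}$. If $m>2e$, Newton's lemma for the equations $f_{n+1},\dots,f_N$ lifts the result to an arc $\gamma'\equiv\gamma\bmod\zeta^{m-e}$. It lies on $X_0$ because $f_0(\gamma')\ne0$. For $m$ large, $\ord_{\gamma'}\cR=r$.

We first show that $\gamma'$ defines a divisorial valuation. For a polynomial $P$ in $z$, we have
\begin{equation}\label{eq:der}
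\frac{\partial}{\partial b_{im}}P(z(\gamma'))=\zeta^m\frac{\partial P}{\partial z_i}(z(\gamma')).
\end{equation}
A non-zero $P$ of least degree vanishing on $z(\gamma')$ would have all partial derivatives zero. It would be a constant or a $p$-th power, which is absurd. So $z(\gamma')$ is dominant, and so is $\gamma'$.

Suppose that $z(\gamma')$ lifts to a smooth birational model of $\Aff^n$, with local coordinates $y$. By \eqref{eq:der} and the chain rule, $\det(\partial z/\partial y)$ has order at most $nm$ along the arc. If the centre of the arc has codimension at least two, shrink the model so that its closure is smooth, and blow it up. This increases the order. So after finitely many steps the centre is a divisor. Hence the valuation $\ord_{\gamma'}$ of $k(X)$ has residual transcendence degree $n-1$, and is a positive integer multiple of $\ord_G$ for a divisor $G$ over $X$.

Choose a smooth model $X_1\to X_0$ containing the generic point of $G$, with \'etale coordinates $y$. Then $\gamma'$ lifts to $X_1$, and $J=\det(\partial z/\partial y)$ satisfies $\ord_{\gamma'}J\geq r+a(G)$. Put $h=\lceil r\rceil+1$ and $\epsilon=\min\{h,\ord_{\gamma'}J\}$, and assume that $m\geq2h$. Let $\mathcal J$ be the set of jets modulo $\zeta^m$ on $X_1$ that are centred on $G$ and satisfy $\ord J\geq\epsilon$. Its dimension is at most $nm-1$.

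For $y\in\mathcal J(k)$ and $v\in(\zeta^{m-h}k[\zeta]/\zeta^m)^n$, we have $y+v\in\mathcal J$ and
\[
z(y+v)=z(y)+(\partial z/\partial y)\,v.
\]
By the theory of elementary divisors, the vectors $v$ with $(\partial z/\partial y)v=0$ form a space of dimension at least $\epsilon$. So $z(\mathcal J)$ has dimension at most $nm-1-\epsilon$. It contains $z(\gamma)\bmod\zeta^m$, and $\epsilon\geq r+\min\{1,a(G)\}$.
\end{proof}

\subsection{Deforming a disc}

For a complete Noetherian local ring $B$ with residue field $k$, put
\[
B\{\zeta\}=\varprojlim_j\,(B/\fm_B^j)((\zeta)).
\]
Its elements are series that may be infinite in both directions. We write $h_+\in B[[\zeta]]$ for the part of $h$ in non-negative degrees. An element with non-zero reduction in $k((\zeta))$ is a unit. Along an \'etale map, $B\{\zeta\}$-points lift uniquely once a lift of their reduction is given.

Linear coordinates on $\PP^N_V$ are \emph{adapted} to a disc $s$ if $x_0\neq0$ at its centre and $z$ is \'etale at the generic point of its arc $\gamma$. General coordinates are adapted. We then put $r(s)=\ord_\gamma\cR$. Let $\pr\colon\cC\to\Aff^{n+1}$ be the projection to the coordinates $x_0,\dots,x_n$.

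\begin{lemma}\label{lem:deform}
Let $s$ be a disc of degree $d$ over $R$, with adapted coordinates, and put
\[
\ell=K_X\cdot\beta(s)+(n+1)d+r(s).
\]
Let $e_1,\dots,e_M\in R[\zeta]^{n+1}$. There are a prime $\mathfrak r\subset(u_1,\dots,u_M)$ of $R[[u_1,\dots,u_M]]$, of height at most $\ell$, and a family $\bs$ over $R[[u]]/\mathfrak r$, such that $\bs|_{u=0}=s$ and $\pr(\bs)=\pr(s)+\sum u_je_j$.
\end{lemma}

\begin{proof}
Put $K=R[1/\pi]$ and $O=R[[\zeta]][1/\pi]$. The Jacobian of $\pr$ on $\cC^\circ$ is a section of $K_\cX+(n+1)A$, whose divisor restricts to $\cR$ on $X_0$. Apply Lemma \ref{lem:cons}(ii) to a Cartier multiple of this divisor. It shows that
\[
O':=\operatorname{coker}\big(d\pr\colon s^*T_{\cC^\circ/R}\to O^{n+1}\big)
\]
has dimension $\ell$ over $K$.

By \'etaleness, there is a unique $\bs\in\cC(R[[u]]\{\zeta\})$ with the prescribed projection and with the same reduction as $s$. Let $\mathfrak a\subset R[[u]]$ be generated by the coefficients of the negative powers of $\zeta$ in $\bs$. By uniqueness $\bs|_{u=0}=s$, so $\mathfrak a\subset(u)$. The completion of $R[[u]]_{(u)}$ is $K[[u]]$. By Krull's height theorem, it suffices to show that $\hat{\mathfrak a}=\mathfrak aK[[u]]$ is generated by $\ell$ elements.

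Let $\fn=(u)\subset K[[u]]$, and choose $j$ with $\hat{\mathfrak a}\cap\fn^j\subset\fn\hat{\mathfrak a}$. The surjection
\[
S'=K[[u]]/(\fn\hat{\mathfrak a}+\fn^j)\longrightarrow S=K[[u]]/(\hat{\mathfrak a}+\fn^j)
\]
has kernel $Q=\hat{\mathfrak a}/\fn\hat{\mathfrak a}$. Since $R[[u]]\{\zeta\}=R\{\zeta\}[[u]]$, we can view $\bs$ as a point with values in $R\{\zeta\}[1/\pi]\otimes_KS'$. Its image over $S$ has no negative terms, so it lies in $\cC^\circ(O\otimes_KS)$. By smoothness, this image lifts to $s'\in\cC^\circ(O\otimes_KS')$.

The difference $\pr(\bs)-\pr(s')$ lies in $O^{n+1}\otimes Q$. Its class in $O'\otimes Q$ lies in $O'\otimes Q'$ for a subspace $Q'\subset Q$ of dimension at most $\ell$. Over $S'/Q'$ we can therefore change $s'$ so that $\pr(s')=\pr(\bs)$. Then $s'=\bs$ over $S'/Q'$, by \'etaleness. So $\hat{\mathfrak a}$ vanishes in $S'/Q'$, which means that $Q=Q'$.
\end{proof}

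\subsection{Negative discs of least degree}

\begin{prop}\label{prop:bend}
Suppose that negative discs exist. Among those of least degree there is one, $s$, such that either $K_X\cdot\beta(s)>0$, or $K_X\cdot\beta(s)=0$ and the centre of $s$ lies on a divisor contained in $Z$.
\end{prop}

\begin{proof}
Consider all negative discs over all test rings, together with adapted coordinates. Choose $s$ with the least degree $d$ and, subject to this, the least $r=r(s)$. This is possible because the numbers $r(s)$ are non-negative and have bounded denominators. After a base change, $s$ is defined over $R$. Let $\gamma$ be its arc. Choose $\Delta$ with $e=\ord_\gamma\Delta<\infty$, and take $m$ as in Lemma \ref{lem:jets}.

\emph{Step 1: a family.} Apply Lemma \ref{lem:deform} to the perturbation
\[
\bs_0=s_0+\sum_{0<j<d}u_{0j}\zeta^j,\qquad \bs_i=s_i+\sum_{0\leq j<d+m}u_{ij}\zeta^j\quad(1\leq i\leq n).
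\]
It has $M=(n+1)d+nm-1$ parameters. Choose $D\in\fd$ with $\nu_D(s)=\mu(s)$, and a form $F$ divisible by $x_0$ whose reduction vanishes on $D$ but not on $\gamma$. Let $B$ be the normalization of $R[[u]]/\mathfrak r$ in a finite extension that splits $F(\bs)$. Let $\fq\subset B$ be a prime of height one containing $\pi$. Then
\begin{equation}\label{eq:lower}
\dim B/\fq\geq M-\ell=nm-1-r-K_X\cdot\beta(s).
\end{equation}

\emph{Step 2: the disc does not break.} A prime of $B$ above $(u)$ lies in $B^\circ$ and gives a local test point $\theta$. The only disc attached to it is a translate of $s$, so $\nu_D(\theta)=\mu(s)<0$. By Lemma \ref{lem:cons}, $\nu_D(\theta_\fq)<0$. Hence some $s'=\bs^{\theta_\fq,a}$ is negative.

The series $\bs_0$ has Weierstrass degree $d$, so $s'$ has degree at most $d$. By minimality its degree is $d$. So all roots of $\bs_0$ are congruent to $a$ modulo $\fq$. As $\bs_0(0)=s_0(0)\in\pi R$, we get $a\in\fq$. Thus $\bs\bmod\fq$ is divisible by $\zeta^d$, and $u_{ij}\in\fq$ for $j<d$.

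Write the reduction of $s$ as $\zeta^dt$. The arc $\gamma'$ of $s'$ comes from a point of $X_0((B/\fq)[[\zeta]])$ reducing to $\gamma$, and
\begin{equation}\label{eq:arc}
z_i(\gamma')=z_i(\gamma)+t_0^{-1}\sum_{0\le j<m}u_{i,d+j}\,\zeta^j\qquad(1\leq i\leq n).
\end{equation}
By semicontinuity, $\ord_{\gamma'}\Delta\leq e$ and $\ord_{\gamma'}\cR\leq r$. The coordinates are therefore adapted to $s'$, and minimality gives $\ord_{\gamma'}\cR=r$. By Lemma \ref{lem:zoom} and the minimality of $d$, the centre of $s'$ lies in $Z$.

\emph{Step 3: counting.} By \eqref{eq:arc}, the coefficients of $z(\gamma')\bmod\zeta^m$ generate the fraction field of the image of $k[u]$ in $B/\fq$. The ring $B/\fq$ is finite over the completion of this image at the origin. So the field has transcendence degree at least $\dim B/\fq$. Comparing \eqref{eq:lower} with Lemma \ref{lem:jets}, we obtain
\[
K_X\cdot\beta(s)\geq\min\{1,a(G)\}.
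\]
The centre of $G$ is the closure of $\gamma'(0)$. It lies in $Z$ and contains $\gamma(0)$. Since $X$ is terminal, either $a(G)>0$, or $a(G)=0$ and $G$ is a divisor on $X$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

In the first two subsections we work under the hypotheses of Theorem \ref{thm:main}, with $k$ algebraically closed and $\Lambda=R$ a discrete valuation ring. We fix an ample divisor $H$ on $Y$. In place of $\QQ$-factoriality, we use only that $\phi^*H$, and $E$ in case (a), are $\QQ$-Cartier. Fix an embedding $\cX\subset\PP^N_R$. By Lemma \ref{lem:cartier}, Sections \ref{sec:discs} and \ref{sec:bend} apply.

\subsection{Positivity of discs of bounded degree}

\begin{prop}\label{prop:positive}
Given $d_0$, there is an ample divisor $L'$ on $Y$ with the following property. For every sufficiently divisible $j$, there is a linear system $\fd$ on $X$, agreeing with $|jL'|$ on $U$, such that:
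\begin{itemize}
\item[\textup{(i)}] $\mu(s)\geq0$ for every disc $s$ of degree at most $d_0$;
\item[\textup{(ii)}] $\mu(s)>0$ if, in addition, $s$ has positive degree and its centre lies in $U$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $C>0$ such that $\phi^*H+CA$ is nef. Then $\phi^*H\cdot\beta(s)\geq-Cd_0$ for all discs of degree at most $d_0$. Let $A_T$ denote the pull-back, to $X$ or to $Y$, of an ample divisor on $T$. In each case below we take $j$ such that $jL'$ is very ample and the members of $\fd$ are Cartier. The system $\phi^*|jL'|$ has no fixed divisor.

In case (a), choose $i$ such that $iK_X$ and $iE$ are Cartier. Take a sufficiently divisible $m\geq iCd_0$. Since $H+mK_Y$ is ample over $T$, the divisor $L'=H+mK_Y+m'A_T$ is ample for $m'\gg0$. Put
\[
\fd=\phi^*|jL'|+jmE\subset|j(\phi^*H+mK_X+m'A_T)|.
\]
Every divisor contained in $Z$ is a component of $E$. If (i) fails, Proposition \ref{prop:bend} gives a negative disc of degree at most $d_0$ with $K_X\cdot\beta(s)+\ord_\gamma E\geq1/i$. This is impossible, because
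\[
\mu(s)/j\geq-Cd_0+m\big(K_X\cdot\beta(s)+\ord_\gamma E\big)\geq0.
\]

In case (b), take $L'=H+m'A_T$ with $m'\geq Cd_0$, and $\fd=\phi^*|jL'|$. Now $Z$ contains no divisor. If (i) fails, there is a negative disc of degree at most $d_0$ with $K_X\cdot\beta(s)>0$. Its bubble is not contracted in $T$, so $A_T\cdot\beta(s)\geq1$. This again gives $\mu(s)\geq0$.

Part (ii) follows from (i) and Lemma \ref{lem:zoom}, by induction on the degree. If $h$ is not constant, then $\deg(\Phi\circ h)>0$, because $\Phi$ embeds $U$. If $h$ is constant, some $s^a$ has positive degree and the same centre as $s$.
\end{proof}

\subsection{Lifting a formal neighbourhood}

Let $y$ be a smooth closed point of $Y$ near which $Y\setminus U$ is smooth of codimension two. Choose \'etale coordinates $c_1,\dots,c_{n-1},\zeta$ centred at $y$ on a neighbourhood $Y_1$, with $Y_1\setminus U=\{c_1=\zeta=0\}$. After shrinking $Y_1$, the map $\phi^{-1}$ is given by regular functions $\sigma=(\sigma_0,\dots,\sigma_N)$ with no common zero on $U\cap Y_1$. We regard $\sigma$ as a point of $\cC(k[[c,\zeta]])$.

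\begin{prop}\label{prop:chart}
The point $\sigma$ lifts to $\cC(R[[c,\zeta]])$.
\end{prop}

\begin{proof}
Put $\bar\sigma=\sigma(0,\zeta)$. Renumber the coordinates so that $\bar\sigma_0\neq0$, and let $d_0=\ord\bar\sigma_0$.

The map $(v,\tau)\mapsto\tau\sigma(v)$ identifies $(U\cap Y_1)\times\mathbb G_m$ with an open subset of $\cC^\circ\otimes k$. On it, $(c,\zeta,\tau)$ are \'etale coordinates. Write them as quotients of forms, with a common denominator not vanishing on $\bar\sigma$, and lift these forms to $R$. We obtain
\[
\Theta=(P_1/Q,\dots,P_{n+1}/Q)\colon\cC^\circ\dashrightarrow\Aff^{n+1}_R .
\]
This map is defined and \'etale at the $k((\zeta))$-point $\bar\sigma$. Its components are homogeneous of degrees $0,\dots,0,1$, and $\Theta(\sigma)=(c,\zeta,1)$.

\emph{Step 1: a parameter ring.} To an Artin local $R$-algebra $S$ with residue field $k$, attach the set of lifts $\bs\in\cC(S[[\zeta]])$ of $\bar\sigma$ such that
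\begin{equation}\label{eq:normal}
\Theta(\bs)_+=(c,\zeta,1)\quad\text{for some }c\in(\fm_S)^{\oplus(n-1)}.
\end{equation}
This functor commutes with fibre products. A tangent vector $v$ is determined by $d\Theta(v)$, which has a pole of bounded order and whose non-negative part lies in $k^{n-1}$. So the tangent space is finite-dimensional. By Schlessinger's theorem \cite{Schl}, the functor is pro-represented by a complete Noetherian local ring $\cB$, with universal point $\bs$. By \eqref{eq:normal}, $\cB$ is an $R[[c]]$-algebra. The point $\sigma$ gives an $R[[c]]$-linear surjection $\cB\to k[[c]]$. Let $\fq$ be its kernel.

\emph{Step 2: $\cB_\fq$ is a discrete valuation ring with uniformizer $\pi$.} Put $O_j=R[[c,\zeta]][1/c_1]/\pi^j$. The scheme $\Spec O_1$ maps to $U\cap Y_1$. So we have an isomorphism
\begin{equation}\label{eq:dtheta}
d\Theta\colon\Gamma(\Spec O_1,\sigma^*T_{\cC^\circ/R})\xrightarrow{\ \sim\ }O_1^{n+1}.
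\end{equation}
A $k[[c]]$-linear map $\fq/(\fq^2,\pi)\to k[[c]]$ gives a deformation $\sigma+\varepsilon v$ with $d\Theta(v)_+=0$. By \eqref{eq:dtheta}, $d\Theta(v)$ has no negative terms, so $v=0$. Hence $\fq/(\fq^2,\pi)$ is a torsion module, and $\fq\cB_\fq=\pi\cB_\fq$.

It remains to see that $\pi$ is not nilpotent in $\cB_\fq$. By smoothness, $\sigma$ lifts successively to points $\sigma^{(j)}\in\cC^\circ(O_j)$. By \eqref{eq:dtheta}, we can correct each lift so that $\Theta(\sigma^{(j)})_+=(c,\zeta,1)$, where $\Theta(\sigma^{(j)})$ is computed in $R[[c]]\{\zeta\}[1/c_1]/\pi^j$. For some $e$, the coefficients of $\sigma^{(j)}$ lie in the subring
\[
B_j=(R[[c]]/\pi^j)[\pi/c_1^e]\subset R[[c]]_{(\pi)}/\pi^j .
\]
This ring is finite over $R[[c]]$, and its reduced quotient is $k[[c]]$. So it is complete and local, and $\sigma^{(j)}$ gives a map $\cB\to B_j$. This map induces $\cB_\fq\to R[[c]]_{(\pi)}/\pi^j$. Thus $\pi^{j-1}\neq0$ in $\cB_\fq$ for every $j$.

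\emph{Step 3: there are no other components.} Let $B$ be the image of $\cB$ in $\cB_\fq$. We claim that every prime of $B$ containing $\pi$ contains $\fq$.

Apply Proposition \ref{prop:positive} to $d_0$. Take $j$ so large that $|jL'|$ has a member whose complement $Y_0$ satisfies $y\in Y_0\subset Y_1$. Let $D\in\fd$ be the corresponding divisor. Then $\bs$ is a family over $B$, and $\fq\in B^\circ$. Choose a form $F$ divisible by $x_0Q$ whose reduction vanishes on $D$ but not on $\bar\sigma$. Let $B'$ be the normalization of $B$ in a finite extension that splits $F(\bs)$ and a lift of $\sigma_0$.

Consider first a prime of $B'$ above $\fq$. There $c_1\neq0$, so the attached discs have degree zero and centres in $U\cap Y_0$. Hence $\nu_D$ vanishes at this test point.

Now let $\fq'\subset B'$ be any prime of height one containing $\pi$, and put $\bar B=B'/\fq'$. By Lemma \ref{lem:cons}, $\nu_D(\theta_{\fq'})=0$. The discs $\bs^a:=\bs^{\theta_{\fq'},a}$ have degree at most $d_0$. So Proposition \ref{prop:positive}(i) gives
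\begin{equation}\label{eq:zero}
\nu_D(\bs^a)=\mu(\bs^a)=0\quad\text{for every root }a\text{ of }F(\bs).
\end{equation}
Thus $D$ has the least order of all members of $\fd$ along the arc of $\bs^a$. So every regular function on $Y_0$ is regular along this arc. In particular this holds for $P_i/Q$ with $i\leq n$. Over $\bar B$, the series $P_i(\bs)$ therefore vanishes at each root of $Q(\bs)$ to at least the same order. By Weierstrass division, $P_i(\bs)/Q(\bs)\in\bar B[[\zeta]]$ for $i\leq n$.

By \eqref{eq:normal}, we now have $\Theta(\bs)=(c,\zeta,\tau)=\Theta(\tau\sigma)$ for some $\tau\in\bar B\{\zeta\}$ that reduces to $1$ and satisfies $\tau_+=1$. Since $\Theta$ is \'etale, $\bs=\tau\sigma$. Hence
\[
\bs_0\,\sigma=\sigma_0\,\bs\quad\text{in }\bar B[[\zeta]]^{N+1}.
\]
Let $a\in\bar B$ be a non-zero root of $\bs_0\sigma_0$. The point $(c,a)$, taken over the fraction field of $\bar B$, lies in $U$. So $\sigma(c,a)\neq0$. We also have $\bs(a)\neq0$. Otherwise $\bs^a$ would have positive degree and centre in $U$, against \eqref{eq:zero} and Proposition \ref{prop:positive}(ii). So $\bs_0$ and $\sigma_0$ have the same order at each $a\neq0$. Both have Weierstrass degree $d_0$, so they have the same Weierstrass polynomial.

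It follows that $\tau=\bs_0/\sigma_0$ is a power series, so $\tau=1$ and $\bs=\sigma$ over $\bar B$. This means that $\fq'\supset\fq$. Every minimal prime of $\pi B$ lies under some $\fq'$, which proves the claim.

\emph{Step 4: conclusion.} By Step 3, $B/(\pi,c)$ is Artinian, so $B$ is finite over $R[[c]]$. Also $B\otimes_{R[[c]]}R[[c]]_{(\pi)}=B_\fq$. By Step 2 and Nakayama's lemma, this ring equals $R[[c]]_{(\pi)}$. As $R[[c]]$ is normal, $B=R[[c]]$, and $\bs$ is the required lift.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cU$ be the formal deformation of $U$ given by $\cX$. Let $\cL$ be a line bundle on $\cX$ whose restriction to $U$ extends to $Y$, for instance $\cO_\cX$. By Lemma \ref{lem:good}, we must show that $J_\cL=0$. This is clear if $\Lambda=k$. Otherwise, as $\Lambda$ is reduced, the primes $\mathfrak p$ with $\dim\Lambda/\mathfrak p=1$ have intersection zero. Each $\Lambda/\mathfrak p$ is dominated by a complete discrete valuation ring $R$ with residue field $\bar k$. So it suffices to prove that every $R/\pi^j$ is good for $\cL$.

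Choose $H$ over $k$, and change base to $R$. The assumptions made at the start of this section then hold. On each codimension-two component of $Y\setminus U$ pick a general closed point $y$; it is a smooth point of $Y$. Let $Y'$ be the disjoint union of the schemes $\Spec\widehat\cO_{Y,y}$, deformed to copies of $\Spec R[[c,\zeta]]$. By Proposition \ref{prop:chart}, the map $U'\to X$ extends to a map from an open subset of these copies to $\cX$. The pull-back of $\cL$ is trivial there, because $R[[c,\zeta]]$ is factorial. Now apply Lemma \ref{lem:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
On the normalized graph $\Gamma$, write $K_\Gamma=f^*K_X+E_X=g^*K_Y+E_Y$. As $X$ and $Y$ are terminal, $E_X$ and $E_Y$ are effective, and their components are exactly the exceptional divisors of $f$ and $g$ respectively. The divisor $E_X-E_Y$ is $f$-nef, and $f_*(E_Y-E_X)\geq0$. By the negativity lemma \cite[Lemma 3.39]{KM98}, which holds in every characteristic,
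\begin{equation}\label{eq:neg}
f^*K_X-g^*K_Y=E_Y-E_X\geq0 .
\end{equation}
So every $f$-exceptional divisor is $g$-exceptional, and $\phi$ is a birational contraction. Theorem \ref{thm:main}(a) applies with $T=\Spec k$. If $H^2(Y,\cO_Y)=0$, an ample line bundle extends to the formal deformation, which is then projective by Grothendieck's existence theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
If $K_Y$ is nef, the hypothesis is \eqref{eq:neg}. As above, it implies that $\phi$ is a birational contraction. Let $\eta\notin U$ be a codimension-two point of $Y$, and let $U'$ be the punctured spectrum of $\cO_{Y,\eta}$. There is a sequence of blow-ups of closed points $g\colon\Sigma\to\Spec\cO_{Y,\eta}$ such that $U'\to X$ extends to $f\colon\Sigma\to X$.

Choose a flat deformation of $\cO_{Y,\eta}$ over $\Lambda$. Each centre is cut out by a regular sequence, which can be lifted, so $\Sigma$ deforms compatibly. The obstruction to lifting $f$ lies in $H^1(\Sigma,f^*T_X)\otimes\fm_\Lambda$. By the hypothesis on the canonical divisors, there are maps
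\[
f^*T_X=f^*\Omega^{n-1}_X(-f^*K_X)\to\Omega^{n-1}_\Sigma(-g^*K_Y)=T_\Sigma(K_{\Sigma/Y})\to g^*T_Y(K_{\Sigma/Y}),
\]
which are isomorphisms over $U'$. Moreover $H^1(\Sigma,\cO(K_{\Sigma/Y}))=0$, by induction on the number of blow-ups. So the obstruction vanishes on $U'$, and Lemmas \ref{lem:criterion} and \ref{lem:good} apply.
\end{proof}

\section{Liftability and Hodge numbers}

\begin{proof}[Proof of Corollary \ref{cor:lift}]
All formal deformations of $X$ and $Y$ are projective, and Theorem \ref{thm:minimal} applies in both directions. A deformation of either variety is determined by its restriction to $U$. So over reduced rings we get a bijection between deformations of $X$ and of $Y$, compatible with base change.

(i) Let $\cX$ and $\cY$ correspond. As $Y$ is $\QQ$-factorial, we can embed $\cX$ so that $\cO_U(1)$ extends to a line bundle on $Y$. By Theorem \ref{thm:main}, $\cO_\cX(1)$ induces a formal line bundle on $\cY$, and the coordinates give sections of it. By the existence theorem, they define a rational map $\cY\dashrightarrow\cX$ that is the identity on the formal completion along $U$. By symmetry there is such a map in the other direction, and the two are inverse.

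(ii) Versality gives maps $(R_X)_{\mathrm{red}}\to(R_Y)_{\mathrm{red}}\to(R_X)_{\mathrm{red}}$ whose composite preserves the isomorphism class of the versal family. Since $R_X$ is a hull, this composite is the identity on the relative tangent space. So it is surjective, and therefore bijective, the ring being Noetherian. The same holds for the other composite.

(iii) By Theorem \ref{thm:first}, $h^1(X,T_X)=h^1(Y,T_Y)=:h$. So $R_Y$ is a quotient of $W(k)[[t_1,\dots,t_h]]$. If $R_X$ is a power series ring, then $\dim R_Y=h+1$ by (ii), and the quotient map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
Let $K$ be the fraction field of $W(k)$. By Corollary \ref{cor:lift}(i), there are smooth projective lifts whose generic fibres $X_K$ and $Y_K$ are birational. Their canonical classes are nef, so they are K-equivalent by \eqref{eq:neg}. By Kontsevich's change of variables formula \cite{DL}, they have the same class in the completed Grothendieck ring of $K$-varieties.

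For a smooth projective $K$-variety $M$, put $P(M)=\sum_i[H^i_{\text{\'et}}(M_{\bar K},\mathbb F_p)]\,t^i$. The coefficients lie in the Grothendieck ring of Galois representations modulo $p$. This invariant is multiplicative and satisfies the blow-up relation. By Bittner's presentation \cite{Bit}, it extends to all varieties, with $\deg P(M)\leq2\dim M$. Since $P(\Aff^1)=[\mathbb F_p(-1)]t^2$, it extends to the completed ring, with values in Laurent series in $t^{-1}$. So the \'etale cohomology groups of $X_{\bar K}$ and $Y_{\bar K}$ modulo $p$ have the same composition factors in each degree.

For $i\leq p-2$, the representation $H^i_{\text{\'et}}(X_{\bar K},\mathbb F_p)$ is the image of $H^i_{\mathrm{dR}}(X/k)$, with its Hodge filtration and divided Frobenius maps, under the Fontaine--Laffaille functor \cite{FM, BM}. In this range the functor is exact and fully faithful, and it preserves simple objects \cite{FL}. Hence the graded pieces of the Hodge filtrations on $H^i_{\mathrm{dR}}(X/k)$ and $H^i_{\mathrm{dR}}(Y/k)$ have the same dimensions for $i\leq\dim X$. The Hodge spectral sequences degenerate, because both varieties lift and have dimension less than $p$ \cite{DI}. This proves the claim for $a+b\leq\dim X$, and Serre duality gives the rest.
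\end{proof}

\subsection{Examples}

\begin{itemize}
\item Hirokado \cite{Hir} and Schr\"oer \cite{Schr} constructed smooth Calabi--Yau threefolds in characteristics $2$ and $3$ with no formal lift to characteristic zero. By Theorem \ref{thm:minimal}, no smooth projective variety birational to one of them has a projective lift. These primes are outside the range of \cite{HW23}.
\item The same conclusion holds for the higher-dimensional non-liftable varieties of Achinger--Zdanowicz \cite{AZ} in characteristic $p\geq5$.
\item Let $Y$ be smooth with ample canonical bundle. Every formal deformation of $Y$ is then projective. So $Y$ has a projective lift as soon as one smooth projective model of its function field has.
\item The $\QQ$-factoriality of $X$ cannot be dropped. A deformation that smooths an ordinary double point of a threefold does not induce a deformation of a small resolution.
\end{itemize}

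\section{Final remarks and questions}

Proposition \ref{prop:bend} is proved by counting dimensions, so it gives no information about nilpotents in the base. Theorem \ref{thm:first} treats only the first infinitesimal neighbourhood. The following remains unanswered here.

\begin{question}
In Corollary \ref{cor:lift}, are $R_X$ and $R_Y$ isomorphic? In particular, is liftability to $W_j(k)$ a birational invariant of Calabi--Yau varieties for $j\geq3$?
\end{question}

We used the projectivity of $\cX$ to describe discs as points of a cone. Hypotheses (a) and (b) entered only in Proposition \ref{prop:positive}, to control bubbles of positive $K_X$-degree.

\begin{question}
Does Theorem \ref{thm:main} hold for formal deformations of $X$ that are not projective? Does it hold for an arbitrary K-equivalence of smooth projective varieties, as Wang's conjecture predicts over the complex numbers?
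\end{question}

\end{document}
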